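\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
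\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Stein fillings and smoothability of cusps]{Stein fillings of contact torus bundles and smoothability of cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a cusp singularity is smoothable if and only if its link admits a Stein filling that is not negative definite. This confirms a conjecture of Li, Mak and Min. From any such filling we construct a rational surface containing the dual cycle as an anticanonical divisor. The surface arises as a moduli space of objects in a Fukaya--Seidel category of the filling. We also show that the filling has the intersection form of the complement of this divisor.
\end{abstract}

\maketitle

\section{Introduction}

Much is known about fillings of contact torus bundles over the circle. Golla and Lisca \cite{GL} and Ding and Li \cite{DL} studied negative parabolic and negative hyperbolic bundles. Li, Mak and Min \cite{LMM} then decided fillability for all boundaries of concave circular spherical divisors. See also \cite{OO} and \cite{Ch}. The main tool has been a symplectic cap that turns every filling into a rational or ruled surface. In this paper, we treat the links of cusp singularities. These are positive hyperbolic torus bundles, and they have no such cap.

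Let $a=(a_1,\ldots,a_n)$ be a cyclic sequence of nonnegative integers with $r=a_1+\cdots+a_n>0$. A \emph{cycle of type $a$} on a smooth complex surface is a cycle $D=D_1+\cdots+D_n$ of rational curves with $D\cdot D_i=-a_i$. For $n=1$ this is a nodal rational curve, and for $n\ge2$ we have $D_i^2=-a_i-2$. Such a cycle is negative definite, and $D^2=-r$. Cusp singularities come in dual pairs, and we label a cusp by the type $a$ of the exceptional cycle $D$ of its \emph{dual}. Its own exceptional cycle $D'$ has $r$ components and self-intersection $-n$. Let $(M_a,\xi_a)$ be its link with the canonical contact structure.

A \emph{Looijenga pair} $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle. Looijenga \cite{Lo} proved that if the cusp is smoothable, then there is a Looijenga pair with $D$ of type $a$. He conjectured the converse, which was proved by Gross, Hacking and Keel \cite{GHK}, and again by Engel \cite{En}.

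The minimal resolution gives a negative definite Stein filling of $(M_a,\xi_a)$, while the Milnor fiber of a smoothing is a Stein filling with $b_2^+=1$. Li, Mak and Min \cite[Section 5.4]{LMM} conjectured that if there is no Looijenga pair of type $a$, then all Stein fillings are negative definite. We prove this conjecture.

\begin{theorem}\label{main}
For the cusp singularity with link $(M_a,\xi_a)$, the following are equivalent.
\begin{enumerate}
\item The singularity is smoothable.
\item There is a Looijenga pair $(Y,D)$ with $D$ of type $a$.
\item $(M_a,\xi_a)$ has a Stein filling with $b_2^+>0$.
\item $(M_a,\xi_a)$ has a Stein filling whose intersection form is not negative definite.
\end{enumerate}
\end{theorem}

The new implication is (4)$\Rightarrow$(2). It follows from a more precise result.

\begin{theorem}\label{pair}
Let $W$ be a Stein filling of $(M_a,\xi_a)$ that is not negative definite. Then
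$$c_1(W)=0,\qquad b_1(W)=0,\qquad (b_2^+,b_2^0,b_2^-)(W)=(1,1,9+r-n).$$
Moreover, there is a Looijenga pair $(Y,D)$ with $D$ of type $a$ such that the intersection form of $W$ is $\langle0\rangle\oplus D^\perp$. Here $D^\perp\subset\Pic(Y)$ is the lattice orthogonal to all components of $D$.
\end{theorem}

\begin{remark}
The lattice $\langle0\rangle\oplus D^\perp$ is the intersection form of $Y\setminus D$. Betti number bounds for $W$ were obtained in \cite[Proposition 5.17]{LMM} under the assumption that $D'$ is anticanonical. Betti numbers alone do not give Theorem~\ref{main}. For example, the cusp with $D'=(-2,-4,-12)$ has $9+r-n=0$ and is not smoothable \cite{FM}. By Theorem~\ref{main}, all Stein fillings of its link are negative definite.
\end{remark}

\begin{remark}
The theorem fails for strong fillings, since every cusp link has strong fillings with arbitrarily large $b_2^+$ \cite{KO}. The link of a non-smoothable cusp can also have many negative definite Stein fillings \cite{BNP}. We do not determine the diffeomorphism type of $W$.
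\end{remark}

Hacking and Keating \cite{HK} start from a Looijenga pair and construct a Lefschetz fibration whose Fukaya--Seidel category is the derived category of the surface. Our proof goes in the opposite direction. A Lefschetz fibration on $W$ gives a category $\cC$ that behaves like the derived category of a surface with anticanonical divisor $D$. The points of $D$ define objects of $\cC$, and we show that these move in an algebraic surface with $p_g=0$. Generic local systems on the vanishing cycles supply so many line bundles on this surface that Noether's formula forces $D$ to be anticanonical.

Several ideas are borrowed. The use of conjugation and rank one reduced Floer homology to control indefinite Stein fillings follows Lin \cite{Lin}. Recovering a surface from point-like objects goes back to Mukai and to Bridgeland and Maciocia \cite{BM}; their orthogonality argument needs a $t$-structure, which we lack, and Proposition~\ref{orth} replaces it. Local rings like the one in Lemma~\ref{unobstructed} appear in \cite{VdB}. Passing to a generic deformation to remove unwanted classes is modeled on \cite{HMS}.

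Section 2 collects preliminaries. In Section 3, we determine the Betti numbers of $W$ and choose a Lefschetz fibration on it. We construct the category in Section 4 and the surface in Section 5. Theorems~\ref{main} and \ref{pair} are proved in Section 6.

\section{Preliminaries}

\subsection{Open books of cusp links}
Let $V'$ and $V$ be plumbing neighborhoods of $D'$ and $D$. Then $\partial V'=M_a$ and $\partial V=-M_a$ \cite{Ne}. Both deform to Stein domains \cite{BdO}, with first Chern classes dual to $D'$ and $D$. These classes are nonzero and vanish on the boundary. We have $H^1(M_a;\Z)=\Z$.

Let $\Sigma$ be a torus with $n$ holes, with boundary-parallel curves $\delta_1,\ldots,\delta_n$. Let $\mu_1,\ldots,\mu_n$ be parallel meridians, with $\mu_i$ between the $i$-th and the $(i+1)$-st hole, and let $\ell$ be a longitude. Write $t_\gamma$ for the right-handed Dehn twist along $\gamma$. The contact structure $\xi_a$ is supported by the open book with page $\Sigma$ and monodromy
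$$\phi_a=t_{\delta_1}\cdots t_{\delta_n}\,t_{\mu_1}^{a_1}\cdots t_{\mu_n}^{a_n};$$
see \cite{BO}, \cite{GM} and \cite[Section 4]{BNP}. The \emph{standard framing} of $\Sigma$ is the restriction of a constant framing of the closed torus. Every nonseparating simple closed curve has winding number zero for it.

\begin{lemma}\label{model}
If all $a_i$ are large enough, then $\phi_a$ is a product of $12+r$ right-handed twists along nonseparating curves, one of which meets each $\mu_i$ once.
\end{lemma}

\begin{proof}
For $n=1$, use $t_{\delta_1}=(t_{\mu_1}t_\ell)^6$. To pass from $n$ to $n+1$, split the last hole in two, and let $\delta$ enclose the two new holes. The lantern relation reads $t_{\delta_n}t_{\delta_{n+1}}t_{\mu_{n-1}}t_{\mu_{n+1}}=t_\delta t_{\mu_n}t_\nu$ with $\nu$ nonseparating. Combined with a factorization for $n$ holes, it gives one for $n+1$ holes, in which $r$ and the number of twists both grow by two. Any $a_i$ can then be increased.
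\end{proof}

\subsection{Floer homology of cusp links}
We use Heegaard Floer homology over $\mathbb{F}_2$ and the formal properties of its cobordism maps \cite{OS}. We need three further facts.

\begin{itemize}
\item[(H1)] The group $HF^+_{\rm red}(\pm M_a)$, summed over all spin$^c$ structures, has dimension one. For a torsion spin$^c$ structure, $HF^\infty$ has dimension one in each degree \cite[Section 6]{Ba}.
\item[(H2)] Suppose a $4$-manifold $W$ has two Stein structures whose spin$^c$ structures $\fs_1\neq\fs_2$ agree on $\partial W$. Let $\xi_1,\xi_2$ be the induced contact structures. Then the map $F^+_{W,\fs_i}:HF^+(-\partial W)\to HF^+(S^3)$ sends $c(\xi_i)$ to the bottom generator, and sends $c(\xi_j)$ to zero for $j\ne i$. The first assertion holds for any Stein structure \cite{Pl}.
\item[(H3)] If $\eta$ is a $1$-cycle in a torus bundle with nonzero intersection number with the fiber, then the monopole Floer homology with local coefficients $\Gamma_\eta$ has dimension one \cite[Theorem 42.7.1]{KM}.
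\end{itemize}

\subsection{Fukaya categories of surfaces}
All categories are split-closed pretriangulated dg categories over $\C$, and all functors are derived. We write $\bS$ for Serre functors.

Let $\Sigma'$ be a framed compact surface with boundary, and let $\Lambda\subset\partial\Sigma'$ be a finite set of stops. The partially wrapped Fukaya category $\cW(\Sigma',\Lambda)$ is $\Z$-graded \cite{HKK}. Graded arcs define objects, and so do graded closed curves with local systems. A closed curve can be graded when its winding number is zero. Let $\cF$ be the subcategory of objects orthogonal to the linking arcs of the stops. It contains the closed curves and embeds in the wrapped category $\cW(\Sigma')$. We use the following facts.

\begin{itemize}
\item[(F1)] Taking the quotient by a linking arc removes the stop. Taking the quotient by an embedded arc cuts the surface along it \cite{GPS}, \cite{CJS}.
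\item[(F2)] A homologically nontrivial graded simple closed curve $\beta$ with a rank one local system is a spherical object. Its twist sends an arc, or a simple closed curve with a rank one local system, to its image under $t_\beta$ with some rank one local system. The grading is unchanged away from $\beta$. See \cite[Section 17]{Se} and \cite{Op}. (The local system on $\beta$ extends to $\Sigma'$, so this reduces to the case of trivial holonomy.)
\item[(F3)] There is an equivalence of bimodules $\cF\simeq\cF^\vee[-1]$; see \cite[Sections 3 and 7]{BD}.
\item[(F4)] Let $D$ be the abstract cycle of $n$ rational curves. For the standard framing, $\cW(\Sigma)\simeq D^b(D)$, and closed curves split-generate $\Perf(D)$ \cite[Theorem B]{LP}. With rank one local systems, $\mu_i$ corresponds to the skyscraper sheaves of the smooth points of $D$ on $D_i$. Likewise $\prod t_{\mu_i}^{m_i}(\ell)$ corresponds to the line bundles of multidegree $(m_1,\ldots,m_n)$.
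\end{itemize}

\begin{lemma}\label{holonomy}
There is a homomorphism $h:K_0(\cF)\to\C^*$ such that, for a curve $\beta$ as in {\rm (F2)} with holonomy $\nu$, we have $h(\beta,\nu)=\pm\nu^{\pm1}$. The signs do not depend on $\nu$.
\end{lemma}

\begin{proof}
Choose arcs cutting $\Sigma'$ into one disc. The sides and corners of this disc form a twisted complex $\Pi$ that is zero in $\cW(\Sigma')$ \cite[Section 3]{HKK}. Each arc occurs in $\Pi$ twice, with opposite orientations, hence with shifts of opposite parity. So $\Pi$ defines a class in $K_1(\cW(\Sigma'))$. For $X\in\cF$, let $h(X)\in K_1(\C)=\C^*$ be the image of this class under $\RHom(X,-)$. It is multiplicative in exact triangles, and it is the torsion of the acyclic complex $\RHom(X,\Pi)$.

For $X=(\beta,\nu)$ in minimal position, this complex is a sum of two-term complexes, one for each segment of $\beta$ in the disc. Up to sign, each differential is parallel transport along the segment. The formula follows.
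\end{proof}

\section{Topology of the fillings}

We write $(M,\xi)=(M_a,\xi_a)$. For a Stein filling $W$, the map $\pi_1(M)\to\pi_1(W)$ is onto. Hence $b_1(W)\le1$ and $b_2^0(W)=1-b_1(W)$.

\subsection{Betti numbers}

\begin{proposition}\label{betti}
Let $W$ be a Stein filling of a cusp link that is not negative definite. Then $c_1(W)=0$ and $b_2^+(W)=1$, and the fundamental group of the torus fiber surjects onto $\pi_1(W)$. In particular, $b_1(W)=0$.
\end{proposition}

\begin{proof}
If $b_2^+(W)=0$, then $b_1(W)=0$ and $\chi(W)+\sigma(W)=2$. On the other hand, $\chi(V')+\sigma(V')=0$. Close up $W$ and $V'$ with the same symplectic cap. Since $\chi+\sigma$ is divisible by $4$ for closed symplectic $4$-manifolds, we get a contradiction. So $b_2^+(W)>0$, and all maps $F^+_{W,\fs}$ factor through $HF^+_{\rm red}(-M)$.

Let $\fs$ be the spin$^c$ structure of the Stein structure. If $\fs\ne\bar\fs$, apply (H2) to the Stein structure and its conjugate. Then $c(\xi)$ and $c(\bar\xi)$ are linearly independent in $HF^+_{\rm red}(-M)$, contradicting (H1). So $c_1(W)=0$.

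Let $Z=W\cup_MV$. Then $b_1(Z)=b_1(W)$ and $b_2^+(Z)=b_2^+(W)$. Let $\ft\neq\bar\ft$ be the spin$^c$ structures of the Stein structure on $V$ and of its conjugate. Put
$$\psi=F^+_{V,\ft}+F^+_{V,\bar\ft}:HF^+(M)\to HF^+(S^3).$$
By (H1), conjugation acts trivially on $HF^\infty(M,\ft|_M)$. So $\psi$ vanishes on the image of $HF^\infty(M)$. By (H2), $\psi\ne0$. Thus $\psi$ sends every element that is nonzero in $HF^+_{\rm red}(M)$ to the bottom generator.

Suppose $b_2^+(W)\ge2$. Let $y\in HF^+(M)$ be the image of the top generator of $HF^-(S^3)$ under the mixed map of $(W,\fs)$. The image of $y$ in $HF^-(M)$ is the image of that generator under $F^-_{W,\fs}$. By (H2) and duality, this pairs nontrivially with $c(\xi)$. So $y$ is nonzero in $HF^+_{\rm red}(M)$, and $\psi(y)$ is the bottom generator. Since $H^1(V)\to H^1(M)$ is onto, spin$^c$ structures on $W$ and $V$ glue uniquely. So the coefficient of the bottom generator in $\psi(y)$ is the sum of the mixed invariants of $Z$ for the conjugate structures $\fs\cup\ft$ and $\fs\cup\bar\ft$. This sum is zero, a contradiction. Hence $b_2^+(W)=1$.

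The quotient of $\pi_1(W)$ by the image of the fiber group is cyclic. If it is nontrivial, then $Z$ has a cyclic cover $\tilde Z=\tilde W\cup\tilde V$ of some degree $d\geq2$. Here $\tilde W$ is a Stein filling of the link of a cusp, whose sequence is $a$ repeated $d$ times. We have $b_2^+(\tilde W)>0$, so $b_2^+(\tilde W)=1$. Multiplicativity of $\chi+\sigma$ for $\tilde Z\to Z$ gives $2-b_1(\tilde W)=d(2-b_1(W))$. This is impossible, because $b_1(W)\le b_1(\tilde W)$ and $b_1(W)\le1$.
\end{proof}

For such a filling, $\det TW$ has a trivialization, which is unique up to homotopy.

\begin{lemma}\label{trivialization}
Let $W_0,W_1$ be Stein fillings of the same cusp link, neither of them negative definite. Then they induce homotopic trivializations of $\xi$, and $\chi(W_0)=\chi(W_1)$.
\end{lemma}

\begin{proof}
Let $\eta\subset M$ be a section of the torus bundle. Choose a symplectic cap $C$ with $b_2^+(C)>0$ in which $\eta$ bounds. For instance, attach a Weinstein handle along $\eta$ and then use \cite{KO}. Put $X_j=W_j\cup C$, and let $K_j$ be its canonical class. Let $\nu_j$ be a real $2$-cycle in $X_j$ cut by $M$ along $\eta$, with $\nu_0\cap C=\nu_1\cap C$. Since $W_j$ is exact, the symplectic class of $X_j$ is dual to a real cycle $\zeta$ in $C$ that does not depend on $j$.

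By the pairing formula with local coefficients \cite[Section 3]{KM} and (H3),
$$m_j(s):=\sum_{\mathfrak u}SW_{X_j}(\mathfrak u)\exp\langle c_1(\mathfrak u),s\zeta+\nu_j\rangle=f_j\,g(s),$$
where $f_j$ is a constant and $g$ does not depend on $j$. By Taubes \cite{Ta}, the unique dominant term of $m_j(s)$ as $s\to+\infty$ comes from $K_j$, and as $s\to-\infty$ it comes from $-K_j$. Both have coefficient $\pm1$. Put $\kappa=K_0\cdot\nu_0-K_1\cdot\nu_1$. The constant $|m_0/m_1|$ equals both $e^{\kappa}$ and $e^{-\kappa}$, so $\kappa=0$.

Up to sign, $\kappa$ is the value on $\eta$ of the difference of the two trivializations, which lies in $H^1(M;\Z)=\Z$. So the trivializations agree. It follows that $K_0^2=K_1^2$, so $2\chi+3\sigma$ is the same for $W_0$ and $W_1$. By Proposition~\ref{betti}, this number is $9-b_2^-(W_j)$.
\end{proof}

\subsection{A Lefschetz fibration}
From now on, $W$ is as in Theorem~\ref{pair}. It is the total space of an allowable Lefschetz fibration over the disc, whose boundary open book supports $\xi$ \cite{LoP}, \cite{Pl}. By the Giroux correspondence \cite{Gi}, \cite{BHH}, after stabilizing the fibration we may assume that this open book is an iterated positive stabilization of $(\Sigma,\phi_a)$.

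Thus the fiber $\Sigma'$ is obtained from $\Sigma$ by attaching $1$-handles, with disjoint properly embedded cocores $e_1,\ldots,e_k\subset\Sigma'$. The vanishing cycles $\beta_1,\ldots,\beta_m$ satisfy
\begin{equation}\label{relation}
t_{\beta_1}\cdots t_{\beta_m}=t_{\alpha_k}\cdots t_{\alpha_1}\phi_a .
\end{equation}
Here $\alpha_j$ meets $e_j$ once and misses $e_{j+1},\ldots,e_k$. Orient the $\beta_j$, and let $\partial:\Z^m\to H_1(\Sigma')$ send the $j$-th generator to $[\beta_j]$. Its kernel is $H_2(W)$, and its cokernel is $H_1(W)$.

\begin{proposition}\label{fibration}
The standard framing of $\Sigma$ extends to a framing of $\Sigma'$ in which every $\beta_j$ has winding number zero. We have $\chi(W)=12+r-n$, that is, $m-k=12+r$. There is $v\in\Z^m$ with $\partial v\in H_1(\Sigma)$ and $\partial v\cdot\mu_1=1$.
\end{proposition}

\begin{proof}
Add many copies of each $\mu_i$ to the vanishing cycles. This gives a Stein filling $W_0\supset W$ of $M_{a'}$, where Lemma~\ref{model} applies to $a'$. Let $W_1$ be the filling given by that lemma. It has $b_1=0$, so it is not negative definite, and the standard framing of $\Sigma$ extends to a trivialization of $\det TW_1$.

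The trivialization of $\det TW_0$ restricts to a framing of $\Sigma'$ in which all vanishing cycles have winding number zero. The winding number of a nonseparating curve on a page is the rotation number of its Legendrian realization, and this is unchanged by stabilizing the open book. So, by Lemma~\ref{trivialization}, the framing is standard on $\Sigma$. The same lemma gives $\chi(W_0)=\chi(W_1)=12+\sum a'_i-n$. Removing the added handles gives $\chi(W)$.

The map $H_1(\Sigma)\to H_1(M)$ is onto, and intersection with $\mu_1$ descends to a generator of $H^1(M;\Z)$. By Proposition~\ref{betti}, the torsion subgroup of $H_1(M)$ surjects onto $H_1(W)$. So some class in $H_1(\Sigma)$ with intersection number one with $\mu_1$ dies in $W$.
\end{proof}

In particular, $b_2(W)=11+r-n$ and $b_2^-(W)=9+r-n$.

\section{The category of a filling}

In this section, $D$ is the abstract cycle of $n$ rational curves, and $\chi(\,,\,)$ is the Euler form.

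\begin{proposition}\label{category}
There are a smooth proper category $\cC$, a functor $i^*:\cC\to\Perf(D)$ with right adjoint $i_*:D^b(D)\to\cC$, and a line bundle $N$ of multidegree $(-a_1,\ldots,-a_n)$, with the following properties.
\begin{itemize}
\item[(C1)] $\cC$ is an admissible subcategory of a category with a full exceptional collection.
\item[(C2)] The counit and the unit fit into natural exact triangles
$$i^*i_*G\to G\to G\otimes N^{-1}[2],\qquad \bS X[-2]\to X\to i_*i^*X.$$
\item[(C3)] $K_0(\cC)\cong\Z^{12+r}$, and there is $L\in\cC$ with $\rk i^*L=1$.
\item[(C4)] The lattice of classes $v\in K_0(\cC)$ for which $i^*v$ has rank and multidegree zero, with the form $-\chi$, is isometric to $H_2(W)$. It contains the class $F=[i_*\cO_p]$, which is independent of $p\in D$. If $v$ lies in this lattice and $\det i^*v$ is trivial, then $v\in\Z F$.
\end{itemize}
\end{proposition}

\begin{proof}
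\emph{Step 1. The directed category.}
Frame $\Sigma'$ as in Proposition~\ref{fibration}. Choose stops on every boundary component, separating all endpoints of the $e_j$ from each other, and let $\cB$ be the partially wrapped category. Let $B_j\in\cF\subset\cB$ be the curve $\beta_j$ with a grading and a rank one local system. We choose the local systems in Step 3.

Let $\cA$ be generated by the directed category of $B_1,\ldots,B_m$. It has a full exceptional collection, so $K_0(\cA)=\Z^m$, and $-\chi$ restricts to the intersection form on $\ker\partial=H_2(W)$ \cite{Se}. The natural functor $\iota^*:\cA\to\cF\subset\cB$ has a right adjoint $\iota_*$. Its \emph{twist}, the cone of $\iota^*\iota_*\to\mathrm{id}$, is the composition $T_{B_1}\cdots T_{B_m}$ of spherical twists \cite[Section 5]{Se}.

By (F3), we have maps of $\cA$-bimodules $\cA\to\cF|_{\cA}\to\cA^\vee[-1]$. Their composition is null-homotopic, because the Hochschild homology of a directed category lies in degree zero. Evaluating on pairs $B_i,B_j$ shows that they form an exact triangle. So there is a natural exact triangle
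\begin{equation}\label{cy}
\RHom(X,X')\to\RHom(\iota^*X,\iota^*X')\to\RHom(X',X)^*[-1]
\end{equation}
on $\cA$, and hence on every admissible subcategory of $\cA$.

\emph{Step 2. Removing the stabilizations.}
Put $e=e_k$ and $\alpha=\alpha_k$. By (F2) and \eqref{relation}, the twist sends $e$ to the arc $t_\alpha(e)$. Let $A=\iota_*e$. We get an exact triangle
$$\iota^*A\to e\to t_\alpha(e).$$
The arcs $e$ and $t_\alpha(e)$ can be made disjoint, and the morphisms from $e$ to $t_\alpha(e)$ are spanned by two boundary paths, one at each end. If either path has coefficient zero, then the cone is not orthogonal to the linking arcs next to that end. Since $\iota^*A\in\cF$, both coefficients are nonzero. Thus $\alpha$ can be graded, and $\iota^*A$ is $\alpha$ with a rank one local system. So $\RHom(A,A)=\RHom(\iota^*A,e)$ has dimension one, and $A$ is exceptional.

Let $\cA_1$ be the admissible subcategory of objects $X$ with $\RHom(X,A)=0$, that is, with $\RHom(\iota^*X,e)=0$. By \eqref{cy}, $\iota^*$ is an isomorphism on $\RHom(A,X)$ for $X\in\cA_1$. So the twist of $\iota^*$ is $T_{\iota^*A}$ composed with the twist of $\iota^*|_{\cA_1}$; see \cite[Theorem 4.14]{HS}. The latter twist is therefore an autoequivalence. By (F2), it acts on arcs and curves as $t_{\alpha_{k-1}}\cdots t_{\alpha_1}\phi_a$, up to local systems.

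Repeat this with $e_{k-1},\ldots,e_1$. We obtain an admissible subcategory $\cC\subset\cA$ with
$$K_0(\cC)=\partial^{-1}H_1(\Sigma)\cong\Z^{m-k}.$$
The twist $T$ of $\iota^*|_\cC$ is an autoequivalence that acts on arcs and curves as $\phi_a$, up to local systems. Gradings near the boundary are unchanged.

Let $\cN\subset\cB$ be generated by the linking arcs and the $e_j$. By (F1) and (F4), $\cB/\cN\simeq D^b(D)$. The left orthogonal of $\cN$ embeds in this quotient. Its objects have finite-dimensional morphisms to all of $D^b(D)$, and it contains the closed curves of $\Sigma$. So it is identified with $\Perf(D)$, which we thus regard as a subcategory of $\cF$.

Since $\iota^*\cC$ is left orthogonal to $\cN$, we get $i^*$ and $i_*$, and $T$ descends to an autoequivalence of $D^b(D)$. This proves (C1). Property (C3) follows from Proposition~\ref{fibration}, since $\rk i^*v=\pm\partial v\cdot\mu_1$. The second triangle in (C2) is \eqref{cy}.

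\emph{Step 3. The local systems.}
The Euler form on $K_0(\cC)$ is unimodular and does not depend on the local systems. The class $F=[i_*\cO_p]$ is characterized by $\chi(v,F)=\rk i^*v$. So it depends neither on $p$ nor on the local systems, and it is primitive by (C3). By Lemma~\ref{holonomy}, the numbers $h(B_j)\in\C^*$ can be prescribed arbitrarily. We choose them so that
\begin{equation}\label{generic}
\ker\big(h\circ\iota^*:\Z^m\to\C^*\big)=\Z F.
\end{equation}

The boundary multitwist, graded so as to be trivial near $\partial\Sigma$, acts on closed curves by the shift $[2]$. (Its amount is the winding number of a hole, and its sign is the one in the relation $(T_{\cO_p}T_\cO)^6=[2]$ for $n=1$.) By (F4), it follows that $T\cO_D=N^{-1}[2]$, with $N$ of multidegree $(-a_i)$. It also follows that $T\cO_p=\cO_{p'}[2]$ for smooth $p$, where $p'$ lies on the same component. Now $i^*F=[\cO_p]-[\cO_{p'}]$, so $p'=p$ by \eqref{generic} and Lemma~\ref{holonomy}.

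If $z$ is a node, then $T\cO_z$ is orthogonal to all smooth points, and $\RHom(N^{-1}[2],T\cO_z)=\C$. So $T\cO_z$ is a skyscraper sheaf shifted by $2$. By \cite[Lemma 4.3]{Br}, the kernel of $T[-2]$ is a line bundle on the graph of a map $D\to D$. This map is the identity. So $T\cong-\otimes N^{-1}[2]$, which completes (C2).

For $v\in K_0(\cC)$, the class $\partial v$ vanishes if and only if it pairs trivially with all arcs in $\Sigma$. This means that $i^*v$ has rank and multidegree zero, which identifies the lattice in (C4). Finally, rank and determinant give $K_0(\Perf D)\cong\Z\oplus\Pic(D)$. So if $\det i^*v$ is also trivial, then $i^*v=0$, and $v\in\Z F$ by \eqref{generic}.
\end{proof}

\section{The surface of point-like objects}

This section uses only (C1)--(C3).

\subsection{Deformations of the points of $D$}
Put $P_p=i_*\cO_p$ for $p\in D$. Let $g:\bS[-2]\to\mathrm{id}$ be the transformation in (C2). The unit $i_*G\to i_*i^*i_*G$ is split by the counit. Comparing the two triangles of (C2), we obtain
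\begin{equation}\label{serre}
g_{i_*G}=0,\qquad \bS\, i_*G[-2]\cong i_*(G\otimes N^{-1})\ \text{ naturally in }G.
\end{equation}
In particular, $\bS P_p\cong P_p[2]$.

For a sheaf $G$, the complex $i^*i_*G$ has $H^0=G$ and $H^{-1}=G\otimes N^{-1}$, and no other cohomology. By adjunction, $i_*$ is fully faithful on sheaves, injective on $\Ext^1$, and creates no negative Ext groups. Also $P_p$ and $P_q$ are orthogonal for $p\ne q$. Serre duality and $\chi(P_p,P_p)=0$ now show that $\Ext^j(P_p,P_p)$ has dimensions $1,2,1$ for $j=0,1,2$ and is zero otherwise. We say that such an object has \emph{type $(1,2,1)$}.

By Toën and Vaquié \cite[Corollary 3.22]{TV}, the objects of $\cC$ with $\Ext^{<0}=0$ and $\Hom=\C$ form a $\mathbb{G}_m$-gerbe over an algebraic space $\cM$. This space is locally of finite type, and it is a countable union of open subspaces of finite type. It need not be separated. We write $E_s$ for the object at a point $s$. The functor $i^*$ makes the $P_p$ an algebraic family. So we get a map $j:D\to\cM$ that is injective on points and on tangent vectors. We identify $D$ with its image.

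\begin{lemma}\label{unobstructed}
$\cM$ is smooth of dimension two at every point of $D$.
\end{lemma}

\begin{proof}
The tangent spaces have dimension two and local dimension is upper semicontinuous. So it suffices to treat a smooth point $p$ of $D$. Put $P=P_p$.

By Koszul duality \cite{Seg}, the subcategory generated by $P$ consists of the complexes with finite-dimensional cohomology over a complete free dg algebra. This algebra has two generators in degree $0$ and one in degree $-1$, whose differential we call $\rho$. The quadratic part of $\rho$ is dual to the Yoneda pairing on $\Ext^1(P,P)$, which is nondegenerate by Serre duality. Hence the dg algebra is equivalent to
$$R=\C\langle\langle x_1,x_2\rangle\rangle/(\rho),$$
and the associated graded ring of $R$ is Artin--Schelter regular of dimension two. So $R$ is a Noetherian local domain of global dimension two. On modules $X$ of finite length, the Serre functor is
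\begin{equation}\label{nakayama}
\bS X[-2]\cong\Ext^2_R(X,R)^*.
\end{equation}
The completed local ring of $\cM$ at $p$ is the abelianization of $R$. We show that $R$ is commutative, and hence a power series ring in two variables.

The functor $\bS[-2]$ preserves $P$, so it is the twist by an automorphism of $R$. The transformation $g$ is multiplication by some $w\in R$. Thus $wb=\sigma(b)w$ for all $b\in R$, where $\sigma$ is this automorphism or its inverse.

By \eqref{serre}, $w$ kills $i_*G$ for every torsion sheaf $G$ at $p$. Conversely, a module $X$ killed by $w$ is a summand of $i_*i^*X$. Since $i^*X$ is a sum of shifted torsion sheaves at $p$, the module $X$ is of the form $i_*G$. Therefore $R/(w)\cong\hat\cO_{D,p}=\C[[y]]$. By \eqref{serre} again, $\sigma$ is inner, hence trivial, on $R/(w)$. Lift $y$ to $R$. Then $w$ and $y$ generate $R$ topologically, $\sigma(w)=w$, and
$$wy-yw=(\sigma(y)-y)w.$$
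In particular, $R/(w^2)$ is commutative.

Suppose that $R_l=R/(w^l)$ is commutative for some $l\ge2$. Then $R_l\cong\C[[w,y]]/(w^l)$, and $\sigma(y)=y+bw^{l-1}$ for some $b\in R$. For an $R_l$-module $X$ of finite length, Rees's lemma gives
$$\Ext^2_R(X,R)\cong\Ext^1_{R_l}(X,w^{-l}R/R).$$
The bimodule $w^{-l}R/R$ is $R_l$ twisted by $\sigma^{\pm l}$. Since $R_l$ is a commutative Gorenstein ring of dimension one, $\Ext^1_{R_l}(X,R_l)^*\cong X$ naturally. So by \eqref{nakayama}, $\bS[-2]$ acts on $R_l$-modules as the twist by $\sigma^{\pm l}$. It also acts as the twist by $\sigma^{\pm1}$. Hence $\sigma^c$ is inner, and so trivial, on $R_l$, where $c=l-1$ or $c=l+1$.

But $\sigma^c(y)\equiv y+cbw^{l-1}$ modulo $w^l$, and $c\ne0$. So $\sigma(y)\equiv y$ modulo $w^l$, and $R_{l+1}$ is commutative. The lemma follows by induction.
\end{proof}

\subsection{The universal family}
The smooth points of $\cM$ of type $(1,2,1)$ and local dimension two form an open subspace. Let $S'$ be its connected component containing $D$. We have $\chi(L,E_s)=1$ on $S'$, so $\det\RHom(L,-)$ trivializes the gerbe. Let $\cE$ be a universal family. Define
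$$\Psi:\cC\to\Perf(S'),\qquad \Psi X=\RHom(X,\cE)^\vee .$$
Its fiber at $s$ is $\RHom(X,E_s)^*$. For some line bundle $\cL$ on $D$, we have
\begin{equation}\label{restriction}
j^*\Psi X\cong i^*X\otimes\cL .
\end{equation}
Applying $\Psi$ to $\cE$ gives a perfect complex $\cK$ on $S'\times S'$ with fibers $\RHom(E_s,E_t)^*$. The identity morphisms give a map $\cK\to\cO_\Delta$.

\begin{lemma}\label{diagonal}
If $\bS E_s\cong E_s[2]$, then $\cK\to\cO_\Delta$ is an isomorphism near $(s,s)$.
\end{lemma}

\begin{proof}
Work in an étale chart. Near $(s,s)$, $\cK$ is a complex $\cO\to\cO^2\to\cO$ whose differentials vanish at $(s,s)$. Along $\{s\}\times S'$, their linear parts are given by Yoneda multiplication with $T_sS'=\Ext^1(E_s,E_s)$, which is nondegenerate. So the two entries of the last differential cut out a smooth surface. This surface contains the diagonal, so it equals the diagonal. The first differential is then a multiple of the Koszul relation, and the multiplier is a unit because the linear part is nonzero.
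\end{proof}

Consider the closed set of $(s,p)\in S'\times D$ with $\RHom(E_s,P_p)\neq0$. By Lemma~\ref{diagonal}, it is the disjoint union of the diagonal of $D$ and a closed set. The projection of the latter to $S'$ is closed and misses $D$. Let $S$ be its complement. Thus $S$ is an irreducible smooth algebraic space, and
$$S=D\sqcup\{s\in S' : i^*E_s=0\}.$$
By (C2) and \eqref{serre}, $\bS E_s\cong E_s[2]$ for all $s\in S$. From now on, we restrict everything to $S$.

By Lemma~\ref{diagonal}, the diagonal of $S$ is an immersion, and
$$\supp\cK=\Delta\sqcup\Xi$$
with $\Xi$ closed. The set $\Xi$ is symmetric by Serre duality, and it misses $D\times S$. Write $\supp\Psi E_s=\{s\}\sqcup\Xi_s$. The closure of $\Delta$ lies in $\supp\cK$. So a locally closed subspace $Z\subset S$ with $(Z\times Z)\cap\Xi=\emptyset$ is separated.

If $G$ is a bounded coherent complex on $S$ with complete support, put $\Phi G=R\Gamma(S,\cE\otimes G)\in\cC$. Then $\Phi\cO_s=E_s$ and
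$$\RHom(X,\Phi G)=\RHom(\Psi X,G).$$
Let $\Psi_sX$ denote the completed stalk of $\Psi X$ at $s$.

\begin{lemma}\label{functors}
\begin{enumerate}
\item Let $Z\subset S$ be closed and complete, with $(Z\times Z)\cap\Xi=\emptyset$. For $G\in D^b_Z(S)$, the counit $\Psi\Phi G\to G$ is an isomorphism near $Z$, so $\Phi$ is fully faithful on $D^b_Z(S)$. If moreover $Z$ misses $D$ and is a nonempty open subset of $\supp\Psi E_s$, then $E_s\in\Phi(D^b_Z(S))$.
\item Let $s\notin D$, and let $G$ be a complex of finite length at $s$. For all $X\in\cC$, the functor $\Psi_s$ induces isomorphisms
$$\RHom(X,\Phi G)\cong\RHom(\Psi_sX,G),\qquad\RHom(\Phi G,X)\cong\RHom(G,\Psi_sX).$$
\item If $\supp\Psi X\cap\supp\Psi X'$ has an isolated point outside $D$, then $\RHom(X,X')\ne0$.
\item Each $\Xi_s$ is a union of curves, possibly empty.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim holds because the kernel of $\Psi\Phi$ is $\cK$. For the second, let $G$ be the summand of $\Psi E_s$ supported on $Z$, and let $X$ be the fiber of the adjoint map $E_s\to\Phi G$. Then $\Psi X$ vanishes near $Z$, so $\RHom(X,\Phi G)=0$. Since $i^*\Phi G=0$, we have $\bS\Phi G\cong\Phi G[2]$, and so $\RHom(\Phi G,X)=0$ as well. Thus $E_s\cong\Phi G\oplus X$, and $X=0$ because $E_s$ is indecomposable.

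(2) The first isomorphism is the adjunction. For the second, it suffices to take $G=\cO_s$. The two sides have the same dimension in each degree, by the first isomorphism and Serre duality in $\cC$ and on $S$. If $f:E_s\to X$ is nonzero, Serre duality gives $f':X\to E_s[2]$ with $f'f\neq0$. By (1), $\Psi_s(f'f)\ne0$. So $\Psi_sf\neq0$.

(3) Let $s$ be the isolated point. The complex $\RHom(\Psi_sX,\Psi_sX')$ is nonzero and has finite length, so it equals its local cohomology. Hence a nonzero morphism $\Psi_sX\to\Psi_sX'[l]$ factors through a complex $G$ of finite length. By (2), both factors lift to $\cC$. Their composition $X\to\Phi G\to X'[l]$ is nonzero.

(4) The set $\Xi_s$ misses $D$, so it is not all of $S$. Suppose $t$ is an isolated point of it. By (1), $E_s\cong\Phi G$ with $G$ of finite length at $t$. Since $G$ has no negative self-extensions and only scalar endomorphisms, $G\cong\cO_t[l]$. So $E_s\cong E_t[l]$, and the shift $[l]$ preserves the component $S'$. It then preserves the generic graded dimension of $\RHom(L,\cE)$, which is nonzero and bounded. So $l=0$ and $s=t$, a contradiction.
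\end{proof}

\subsection{Orthogonality}
Here \emph{general} means outside a countable union of proper closed subsets.

\begin{proposition}\label{orth}
For general $s\in S$, the set $\Xi_s$ is empty.
\end{proposition}

\begin{proof}
Suppose not. Then $\Xi_s$ is a nonempty union of curves for general $s$.

\emph{Step 1. These curves are fibers of a pencil of positive genus.}
No curve lies in all $\Xi_s$, since $\Xi_p=\emptyset$ for $p\in D$. So, for general $s$, every component of $\Xi_s$ meets a fixed affine open subset of $S$, and there are finitely many components. For general $s$ and $s'$, the objects $E_s$ and $E_{s'}$ are orthogonal, and $\Xi_s$ and $\Xi_{s'}$ have no common component. By Lemma~\ref{functors}(3), $\Xi_s$ and $\Xi_{s'}$ are disjoint.

Thus the components move in finitely many covering families whose general members are pairwise disjoint. Two different members cannot pass through a general point of $S$, because an isolated intersection persists under deformation. So the components are fibers of a single morphism $x$ from $S$ to a smooth curve, whose general fiber is smooth and irreducible. The general fiber misses $D$, so $x$ is constant on $D$.

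For \emph{every} $t\in S$, each curve in $\Xi_t$ lies in a fiber of $x$. Otherwise $\Xi_t$ would meet the general $\Xi_s$ in an isolated point, and then $E_t$ would not be orthogonal to the general $E_s$. So if $\Xi_t$ meets a general fiber, it contains that fiber. This has two consequences. First, since $t\notin\Xi_t$, a general fiber $\Theta$ satisfies $(\Theta\times\Theta)\cap\Xi=\emptyset$, and so it is separated. Second, by the symmetry of $\Xi$, the set $\Xi_s$ is the same for all $s\in\Theta$. We call it $\Xi_\Theta$. It is a finite union of general fibers other than $\Theta$. (Enlarge the countable set of excluded fibers so that it is invariant under this correspondence.)

Choose an analytic neighborhood $U$ of $D$ with $(U\times U)\cap\Xi=\emptyset$. It is a Hausdorff complex surface, on which a fiber of $x$ contains the cycle $D$. Blow up so that this fiber has normal crossings. Over each curve of the cycle, every piece of a nearby fiber is joined by annuli to pieces over both neighboring curves. So a nearby fiber contains a nonseparating annulus. Hence the smooth completion of a general fiber has genus at least one.

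\emph{Step 2. A general fiber is a complete elliptic curve.}
Let $\gamma\in S\setminus D$, and let $u$ be a local equation of a smooth curve through $\gamma$. Let $\cC_u\subset\cC$ consist of the objects $X$ for which the cone $G_X$ of $u:\Psi_\gamma X\to\Psi_\gamma X$ has finite length. By Lemma~\ref{functors}(2), the maps $\Psi_\gamma X\to G_X$ and $G_X[-1]\to\Psi_\gamma X$ lift canonically to $\cC$. Define functors $H^\pm$ on $\cC_u$ by the exact triangles
$$H^-X\to X\to\Phi G_X,\qquad\Phi G_X[-1]\to X\to H^+X .$$
The functor $\Psi_\gamma$ takes both $H^-X\to X$ and $X\to H^+X$ to multiplication by $u$. By Lemma~\ref{functors}(2) again, the triangle defining $H^-X$ is a rotation of the one defining $H^+(H^-X)$, and conversely. So $H^+$ and $H^-$ are mutually inverse autoequivalences of $\cC_u$.

Let $\Theta$ be a general fiber, and let $\Gamma\subset\Xi_\Theta$ be a component. Choose a function $u$ that is regular near a nonempty open set $\Gamma_1\subset\Gamma$ and étale on $\Gamma_1$. For $\gamma\in\Gamma_1$, let $H^\pm_\gamma$ be defined by $u-u(\gamma)$, and let $\lambda_\gamma$ be the germ at $\gamma$ of the divisor $u=u(\gamma)$. Suppose $\Psi X$ is supported on $\Gamma$ near $\Gamma$. Then $X$ is in the domain of $H^\pm_\gamma$. Since $\Xi_\gamma$ misses $\Gamma$, we have
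\begin{equation}\label{hecke}
\Psi H^\pm_\gamma X\cong\Psi X\otimes\cO(\pm\lambda_\gamma)\quad\text{near }\Gamma.
\end{equation}
Fix $\gamma_0\in\Gamma_1$, and put
$$E_{\theta,\gamma}=H^+_{\gamma_0}H^-_\gamma E_\theta,\qquad(\theta,\gamma)\in\Theta\times\Gamma_1 .$$
These objects form an algebraic family. Indeed, the complexes $G_X$ that occur form perfect families with support finite over $\Theta\times\Gamma_1$. The isomorphisms of Lemma~\ref{functors}(2) hold in such families, since they hold fiberwise.

Each $E_{\theta,\gamma}$ has type $(1,2,1)$ and is killed by $i^*$, and $E_{\theta,\gamma_0}\cong E_\theta$. So the family defines a map from $\Theta\times\Gamma_1$ to the closure of $S$ in $\cM$. At each image point, $\cM$ has dimension at least two and a two-dimensional tangent space, so the image lies in $S$. By \eqref{hecke}, the support of $\Psi E_{\theta,\gamma}$ contains $\Gamma$. So the image lies in $\Xi_\Gamma$, and by connectedness it lies in $\Theta$.

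We obtain an algebraic family of maps $f_\gamma:\Theta\to\Theta$ with $f_{\gamma_0}=\mathrm{id}$. Each is injective, because the $H^\pm_\gamma$ are equivalences. So each extends to an automorphism of the smooth completion of $\Theta$ that preserves the missing points.

This family is not constant. To see this, take a cohomology sheaf of $\Psi E_\theta$ with generic length $l>0$ along $\Gamma$. By \eqref{hecke}, passing to $E_{\theta,\gamma}$ changes its class in $K_0(\Gamma)=\Z\oplus\Pic(\Gamma)$ by $l(\gamma_0-\gamma)$. The completion of $\Gamma$ has positive genus, and $\Pic(\Gamma)$ is the quotient of its Picard group by a finitely generated subgroup. So this change is zero for only countably many $\gamma$.

Thus $\Theta$ has positive genus and infinitely many automorphisms. It must be a complete curve of genus one.

\emph{Step 3. A contradiction.}
Fix a general fiber $\Theta$, and let $\cD=\Phi(D^b_\Theta(S))$. Put $\Omega=\Theta\cup\Xi_\Theta$, a finite union of general fibers. By Lemma~\ref{functors}(1), for each $t\in\Omega$ we have $E_t\cong\Phi G_t$, where $G_t\in D^b_\Theta(S)$ has type $(1,2,1)$. For $t\notin\Omega$, the object $E_t$ is orthogonal to $\cD$.

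The canonical bundle of $S$ is trivial on the formal neighborhood of $\Theta$. So any nonzero sheaf supported on $\Theta$ has $\dim\Ext^1=2\dim\Hom\ge2$. The spectral sequence computing $\Ext^*(G_t,G_t)$ from the cohomology sheaves gives
$$\sum_l\dim\Ext^1(H^lG_t,H^lG_t)\le2 .$$
Hence $G_t$ is a shift of a sheaf with only scalar endomorphisms. A local parameter on the base of $x$ kills this sheaf. So it is a simple, and therefore stable, sheaf on the elliptic curve $\Theta$.

Give stable sheaves their usual phases in $(0,1]$, with the shift $[1]$ adding $1$. Let $\varphi(t)$ be the phase of $G_t$. It is constant on each fiber in $\Omega$, since there the $G_t$ form a connected algebraic family. By stability, for $t\ne t'$ in $\Omega$,
\begin{equation}\label{phase}
\Ext^l(E_t,E_{t'})\ne0\text{ for some }l\le0\quad\Longrightarrow\quad\varphi(t)<\varphi(t').
\end{equation}

Let $\Xi^-\subset\Xi$ be the closed set of pairs $(t,t')$ with $\Ext^l(E_t,E_{t'})\ne0$ for some $l\le0$. Since $\chi(E_t,E_{t'})=0$, the Ext groups at a point of $\Xi$ are not concentrated in degree one. By Serre duality, $\Xi$ is the union of $\Xi^-$ and its transpose. Some component of $\Xi$ dominates both factors, so $\Xi^-$ dominates the first factor.

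Now choose a fiber in $\Omega$ on which $\varphi$ is maximal, and a general point $t$ on it. There is $t'$ with $(t,t')\in\Xi^-$. Then $E_{t'}$ is not orthogonal to $\cD$, so $t'\in\Omega$. By \eqref{phase}, $\varphi(t')>\varphi(t)$. This contradicts the choice of $t$.
\end{proof}

\subsection{Compactification}

\begin{proposition}\label{surface}
There is an open neighborhood $S_1\subset S$ of $D$ with $(S_1\times S_1)\cap\Xi=\emptyset$. It is an open subset of a smooth projective surface $Y'$. We have $\cO_{Y'}(D)|_D\cong N$ and $p_g(Y')=0$.
\end{proposition}

\begin{proof}
Let $S_0\subset S$ be an open neighborhood of $D$ of finite type. By Proposition~\ref{orth} and symmetry, the sets $\Xi_s\cap S_0$ for $s\in S_0$ all lie in a fixed closed subset of dimension at most one. By Lemma~\ref{functors}(4), they are unions of curves that are closed in $S_0$ and miss $D$. Removing these finitely many curves gives $S_1$.

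The space $S_1$ is separated, so it has a smooth compactification $Y'$, by \cite{CLO} and resolution of singularities. A smooth proper algebraic space of dimension two is projective \cite[Chapter V]{Kn}. The map $j:D\to Y'$ is a closed embedding.

Taking right adjoints in \eqref{restriction} gives $i_*\cO_D\cong\Phi j_*\cL$. By Lemma~\ref{functors}(1),
$$i^*i_*\cO_D\otimes\cL\cong j^*\Psi\Phi j_*\cL\cong j^*j_*\cL .$$
Comparing $H^{-1}$ and using (C2), we get $N\cong\cO_{Y'}(D)|_D$.

By (C1), $\cE$ is an iterated cone of finitely many objects $A\boxtimes Q$, where $A$ is a member of the exceptional collection and $Q\in\Perf(S_1)$. So on $S_1\times S_1$, the complex $\cK\cong\cO_\Delta$ is an iterated cone of external products of perfect complexes. On a dense open subset $S_2\subset S_1$, all these complexes have free cohomology. So $[\Delta]=\mathrm{ch}_2(\cO_\Delta)$ vanishes in $CH^2(S_2\times S_2)_\Q$.

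Thus the diagonal of $Y'$ is rationally equivalent, with $\Q$-coefficients, to a cycle supported on $(B\times Y')\cup(Y'\times B)$ for some curve $B$. Such a cycle acts as zero on $H^{2,0}(Y')$, as in \cite{BS}. Hence $p_g(Y')=0$.
\end{proof}

\section{Smoothability of cusp singularities}

\subsection{Proof of Theorem~\ref{pair}}
The first assertions follow from Propositions~\ref{betti} and \ref{fibration}. Starting from $Y'$, contract $(-1)$-curves disjoint from $D$ until none remain, and call the result $Y$. Then $D\subset Y$ is a cycle of type $a$, and $p_g(Y)=0$. Put $q=h^1(\cO_Y)$.

The restriction map $\Pic^0(Y)\to\Pic^0(D)=\C^*$ is trivial, since its source is an abelian variety. So $H^1(\cO_Y)\to H^1(\cO_D)$ is zero. By duality, the nowhere vanishing section of $\omega_D$ lifts to a section of $K_Y+D$. Thus
$$K_Y+D\sim Z,$$
where $Z$ is effective and disjoint from $D$. A curve with negative degree on $Z$ would be a $(-1)$-curve disjoint from $D$. So $Z$ is nef, and $Z^2\ge0$.

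We have $K_Y^2=Z^2-r$, so Noether's formula gives $b_2(Y)=10+r-8q-Z^2$. Let $D^\perp$ be the subgroup of the Néron--Severi group orthogonal to the components of $D$. These components are linearly independent, so
\begin{equation}\label{upper}
\rk D^\perp\le10+r-n-8q-Z^2 .
\end{equation}
Restriction to $D$ defines a homomorphism $\pi:D^\perp\to\Pic^0(D)=\C^*$.

Let $v\in H_2(W)\subset K_0(\cC)$. The line bundle $\det\Psi v$ on $S_1$ extends to $Y'$. After a twist by exceptional curves, which miss $D$, it descends to $Y$. Since $i^*v$ has rank zero, \eqref{restriction} shows that its restriction to $D$ is $\det i^*v$. So by (C4), the image of $\pi$ contains a copy of $H_2(W)/\Z F$. This group has rank $10+r-n$.

Comparing with \eqref{upper}, we find that $q=0$ and $Z^2=0$, and that the kernel of $\pi$ is torsion. Any effective divisor disjoint from $D$ lies in this kernel, so it is zero. In particular, $Z=0$, and $D$ is anticanonical. Since $q=0$ and $h^0(2K_Y)=0$, the surface $Y$ is rational by Castelnuovo's criterion. So $(Y,D)$ is a Looijenga pair, and $\Pic(Y)$ is unimodular of rank $10+r$.

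It remains to identify the intersection form. We have seen that $Y$ contains no curve disjoint from $D$. So the complement of some finite subset of $Y$ is identified with an open subset of $S_1$. Choose a basis of $\Pic(Y)$, and write each element as a difference of two smooth curves $C_1,C_2$ that avoid this finite set. Send the element to $[\Phi\cO_{C_1}]-[\Phi\cO_{C_2}]\in K_0(\cC)$.

Let $F^\perp\subset K_0(\cC)$ be the kernel of $\chi(-,F)=\chi(F,-)$. By Lemma~\ref{functors}(1), we obtain a homomorphism
$$\Pic(Y)\to F^\perp/\Z F$$
that carries the intersection form to $-\chi$. By (C3), the target is free of rank $10+r$. Since $\Pic(Y)$ is unimodular, this map is an isomorphism. By \eqref{restriction}, $i^*\Phi\cO_C$ has multidegree $(C\cdot D_1,\ldots,C\cdot D_n)$ for any such curve $C$. So by (C4), the isomorphism carries $D^\perp$ onto $H_2(W)/\Z F$. Finally, $F$ is primitive and lies in the radical of $H_2(W)$. Hence $H_2(W)\cong\langle0\rangle\oplus D^\perp$. \qed

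\subsection{Proof of Theorem~\ref{main}}
The equivalence of (1) and (2) is \cite{Lo} together with \cite{GHK}. The Milnor fiber of a smoothing is a Stein filling with $b_1=0$ \cite{GS}. It therefore has $b_2^0=1$ and is not negative definite, so (1) implies (4). Clearly (3) implies (4). By Theorem~\ref{pair}, (4) implies both (2) and (3). \qed

\end{document}
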